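\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathfrak{T}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\nl}{\triangleleft}
\newcommand{\ext}{{\textstyle\bigwedge}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Rad}{Rad}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

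\begin{document}

\title{An infinite family of isospectral class-2-nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many finitely generated torsion-free nilpotent groups which have the same number of subgroups of every finite index, although their complex Lie algebras are pairwise non-isomorphic. Thus the subgroup zeta function does not determine such a group up to finitely many possibilities, even up to commensurability. Families of this kind exist in every nilpotency class greater than one. Our groups of class $2$ also share their normal, conjugacy, isomorphic, pro-isomorphic, and representation zeta functions.
\end{abstract}
\maketitle

\section{Introduction and main result}

This paper answers, in the negative, the question whether a finitely generated torsion-free nilpotent group is determined up to finite ambiguity by its subgroup growth.

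\subsection{Zeta functions of nilpotent groups}
A \emph{$\T$-group} is a finitely generated torsion-free nilpotent group. We write $h(G)$ for the Hirsch length of a $\T$-group $G$. By the \emph{complex Lie algebra} of $G$ we mean the complexification of its rational Mal'cev Lie algebra. Grunewald, Segal, and Smith \cite{GSS} attached to $G$ the \emph{subgroup zeta function}
$$\zeta_G(s)=\sum_{H\le G}|G:H|^{-s},$$
where $H$ ranges over the subgroups of finite index. They also introduced the variants $\zeta^{\nl}_G$, $\zeta^{\mathrm{iso}}_G$, and $\zeta^{\wedge}_G$. In these the sum is restricted, respectively, to normal subgroups, to subgroups isomorphic to $G$, and to subgroups whose profinite completion is isomorphic to that of $G$. Two further variants are $\zeta^{\mathrm{cc}}_G$, which counts conjugacy classes of subgroups by index, and $\zeta^{\mathrm{irr}}_G$, which counts irreducible complex representations by dimension, up to twists by one-dimensional ones; see \cite{HMR,Voll10}.

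\subsection{Isospectral groups}
Two groups are \emph{isospectral} if their subgroup zeta functions coincide. Isospectrality is one of the themes of the open problems collected by Lubotzky and Segal in \cite{LS}. For $\T$-groups, the basic finiteness question is the following.
\begin{quote}
\emph{Can infinitely many pairwise non-isomorphic $\T$-groups be isospectral?}
\end{quote}
Two classical theorems suggest that this cannot happen. By Hermite's theorem, only finitely many number fields share a Dedekind zeta function. By a theorem of Pickel \cite{Pickel}, only finitely many $\T$-groups share a profinite completion. Our main result shows that it does happen.

\begin{theorem}\label{thm:main}
Let $N\ge 10^{13}$ be an integer. There exist $\T$-groups $G_t$, $t\in\Z$, of nilpotency class $2$ and of one and the same Hirsch length, less than $10^{25}N^2$, with the following properties.
\begin{enumerate}
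\item The complex Lie algebras of the groups $G_t$ are pairwise non-isomorphic.
\item The zeta function $\zeta_{G_t}(s)$ is independent of $t$. More generally, so is $\zeta_{G_t\times\Delta}(s)$, for every $\T$-group $\Delta$ with $h(\Delta/Z(\Delta))\le N$.
\end{enumerate}
\end{theorem}

In particular, the $G_t$ are pairwise non-commensurable. The factor $\Delta$ gives isospectral families of any nilpotency class greater than one (Corollary~\ref{cor:class}). None of the variants mentioned above distinguishes the groups either.

\begin{theorem}\label{thm:variants}
The groups in Theorem~\ref{thm:main} may be chosen so that $\zeta^{*}_{G_t}(s)$ is independent of $t$ for every $*\in\{\nl,\mathrm{cc},\mathrm{iso},\wedge,\mathrm{irr}\}$.
\end{theorem}

\subsection{Previous work}
The infinite isospectral families that we know of either involve a single prime or lie outside the class of polycyclic groups.

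\begin{example}
Ilani \cite{Ilani} found infinitely many non-isomorphic pro-$p$ groups with the same zeta function. Klopsch and Voll \cite{KV} found many isospectral soluble $\Z_p$-Lie algebras of dimension $3$. Snopce \cite{Snopce} showed that there are uncountably many non-commensurable isospectral pro-$p$ groups. His argument is that the zeta functions of $p$-adic analytic pro-$p$ groups are rational in $p^{-s}$, by \cite{duS}, and so form a countable set. It does not apply to $\T$-groups, which are countable in number and whose Euler factors must be matched at all primes at once.
\end{example}

\begin{example}
Gelman's formula \cite{Gelman} shows that the Baumslag--Solitar groups $\mathrm{BS}(1,2^k)$, $k\in\N$, are isospectral. These groups are soluble but not polycyclic.
\end{example}

In the nilpotent setting, groups with isomorphic profinite completions are trivially isospectral, but by Pickel's theorem they only form finite families. Coincidences among ideal zeta functions of nilpotent Lie rings of small rank are recorded in \cite{duSW}; see, for instance, \cite[Theorem~2.55]{duSW}.

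\subsection{Related work}
We count subgroups as complements in extensions, a standard method; see \cite[Section~1.3]{LS}. The identity \eqref{eq:trade} between even and odd permutations is a ``trade'' of the kind used to show that a hypergraph or a voting game is not defined by a linear threshold; cf.\ \cite{RRST,TZ}. For normal subgroups and representations we use the fact that a block of the commutator matrix which never drops rank forces some coordinates of the solutions of a system of linear congruences to vanish. This device appears in \cite[Section~2.4]{Voll20}, where it helps to show that certain indices depend only on elementary divisors.

\subsection{Organization and notation}
Section~\ref{sec:proof} contains the construction and the proof of Theorem~\ref{thm:main}. Theorem~\ref{thm:variants} and further consequences are derived in Section~\ref{sec:cor}.

A \emph{lattice} is a free abelian group $V$ of finite rank. Its dual is $V^\vee$, and $V_F=V\otimes F$ for a field $F$. A sublattice is \emph{saturated} if it is a direct summand. The \emph{content} of $v\in V$ is the greatest common divisor of its coordinates, and $v$ is \emph{primitive} if its content is $1$. Annihilators in dual spaces are denoted by $\perp$. Varieties need not be irreducible. We write $\N=\{1,2,\dots\}$, and $v_p$ for the $p$-adic valuation.

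\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Throughout, $N\ge10^{13}$ is fixed.

\subsection{Informal overview}
We construct lattices $X$ and $C$ and a group $G(\psi)$ for each $\psi\in\Hom(\ext^2X,C)$. These groups are extensions of a fixed group by a fixed module, and the extension class is linear in $\psi$. The zeta function of $G(\psi)$ is a sum of terms, each of which is either zero or a quantity independent of $\psi$. The second alternative occurs when $\psi$ lies in a certain subgroup $\Psi$ attached to the term. We find two maps $\phi$ and $\omega$ such that every $\Psi$ which meets the line $\phi+\Z\omega$ contains a fixed multiple $M\omega$. Then every term is constant on $\phi+\Z M\omega$.

The mechanism is as follows. A term determines sublattices of $X$ and of $C$. If $\Psi$ meets the line, then the elementary divisors of these sublattices satisfy three inequalities, whatever their position in $X$ and $C$. The three inequalities imply a fourth. Each of the four places a box of basis vectors of $\Hom(\ext^2X,C)$ in $\Psi$, up to a bounded factor. We arrange that $\omega$ is determined, modulo coboundaries, by about as many linear conditions as there are vectors in three boxes. Four boxes therefore leave enough room to find a representative of a multiple of $\omega$ in $\Psi$.

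\subsection{Generic linear forms}
The following two lemmas let us treat all primes at once.

\begin{lemma}\label{lem:null}
Let $f\colon V\to V'$ be a homomorphism of lattices and $\mathcal{Y}\subseteq V_\C$ a closed cone defined over $\Q$. Suppose that $f(y)\neq0$ for all $y\in\mathcal{Y}\setminus\{0\}$. Then there is $M\in\N$ such that the content of $f(y)$ divides $M$ for every primitive $y\in\mathcal{Y}\cap V$.
\end{lemma}

\begin{proof}
Let $y_i$ be coordinates on $V$ and $f_j$ the coordinates of $f$. By the Nullstellensatz there are $M,k\in\N$ and integral polynomials $g_{ij}$ such that $My_i^k=\sum_j g_{ij}f_j$ on $\mathcal{Y}$, for all $i$. At a primitive point the integers $y_i^k$ have greatest common divisor $1$.
\end{proof}

\begin{lemma}\label{lem:generic}
Let $V$ be a lattice and $\mcE$ a closed subvariety, defined over $\Q$, of the disjoint union of the Grassmannians of $V_\C$. Suppose that $\dim E>\dim\mcE$ for all $E\in\mcE$.
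\begin{enumerate}
\item The forms $f\in V^\vee_\C$ which vanish on some $E\in\mcE$ constitute a proper closed subset of $V^\vee_\C$.
\item If $f\in V^\vee$ lies outside this subset, then there is $M\in\N$ such that $M\in f(E\cap V)$ for every $E\in\mcE$ which is defined over $\Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The variety $\{(E,f): E\in\mcE,\ f(E)=0\}$ has dimension less than $\rk V$, and its projection to $V^\vee_\C$ is proper. This proves (1).

For (2) we may assume that all $E\in\mcE$ have the same dimension $k$. Apply Lemma~\ref{lem:null} to the Pl\"ucker cone over $\mcE$ and the contraction $\ext^kV\to\ext^{k-1}V$ with $f$. If $v_1,\dots,v_k$ is a basis of $E\cap V$, then $v_1\wedge\dots\wedge v_k$ is primitive, and its contraction has content $\gcd(f(v_1),\dots,f(v_k))$.
\end{proof}

\subsection{Two families of subspaces}\label{subsec:families}
Put $a_k=100^kN$ for $0\le k\le6$. For $\sigma$ in the symmetric group $S_3$ put
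$$(i_\sigma,j_\sigma,l_\sigma)=\bigl(a_{\sigma(1)},\,a_{\sigma(2)+3},\,a_{\sigma(3)}\bigr).$$
Then $i_\sigma j_\sigma l_\sigma=10^{18}N^3$ for all $\sigma$. For each of the three \emph{even} permutations $\sigma$, choose lattices $U_\sigma$, $U'_\sigma$, $P_\sigma$ of respective ranks $i_\sigma+2N$, $j_\sigma+2N$, $l_\sigma+2N$. Set
$$X_1=\bigoplus_{\sigma\text{ even}}(U_\sigma\oplus U'_\sigma),\qquad P=\bigoplus_{\sigma\text{ even}}P_\sigma,\qquad C=P^\vee,$$
and $n_1=\rk X_1$, $r=\rk P$. Let $X_0$ be a lattice of rank $n_0=2n_1+2r+2$, and let $X=X_0\oplus X_1$, of rank $n=n_0+n_1$. We identify $X_0^\vee$ with the annihilator of $X_1$ in $X^\vee$. We have $r=1010106N$ and $10^{12}N<n_1<1.011\cdot10^{12}N$, whence
\begin{equation}\label{eq:sizes}
20r<n_0,\qquad n<2n_0,\qquad n+r<N^2,\qquad n^2+r^2<10^{25}N^2.
\end{equation}

Our main objects are the dual lattices
$$W=\ext^2X\otimes P\qquad\text{and}\qquad W^\vee=\Hom(\ext^2X,C).$$
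We regard $w\in W$ also as a trilinear form on $X^\vee\times X^\vee\times C$, alternating in the first two arguments. Thus $w$ has \emph{slices} $w(\cdot,\cdot,c)\in\ext^2X$ and $w(\xi,\cdot,\cdot)\in X\otimes P$. Let
$$K_0=\bigoplus_{\sigma\text{ even}}(U_\sigma\wedge U'_\sigma)\otimes P_\sigma\subseteq W.$$
As $2N\le 0.02\,a_k$ for $k\ge1$, we have
\begin{equation}\label{eq:K0}
\rk K_0\le3\cdot1.02^3\cdot10^{18}N^3<3.2\cdot10^{18}N^3.
\end{equation}

The first family, $\mcE_0$, consists of the subspaces $(\overline U\wedge\overline{U}{}')\otimes\overline P$ of $W_\C$, where $\sigma$ is even and $\overline U$, $\overline{U}{}'$, $\overline P$ are $N$-dimensional subspaces of the complexifications of $U_\sigma$, $U'_\sigma$, $P_\sigma$. It is a closed subvariety of a Grassmannian, defined over $\Q$, of dimension at most $N(n+r)<N^3$. Its members have dimension $N^3$. By Lemma~\ref{lem:generic} we may fix $\phi\in W^\vee$ and $M_0\in\N$ such that
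\begin{equation}\label{eq:phi}
M_0\in\phi(E\cap W)\quad\text{for all $E\in\mcE_0$ defined over $\Q$.}
\end{equation}
In particular, $\phi$ does not vanish on $K_0$.

For the second family, let $\xi_1,\dots,\xi_n$ and $c_1,\dots,c_r$ be any bases of $X^\vee_\C$ and $C_\C$. For $\sigma\in S_3$ consider the \emph{box}
$$\Pi_\sigma=\langle\,\xi_i\wedge\xi_j\otimes c_l : i\le i_\sigma,\ j\le j_\sigma,\ l\le l_\sigma\,\rangle\subseteq W^\vee_\C,$$
and for each \emph{odd} permutation $\tau$ put
\begin{equation}\label{eq:Etau}
E_\tau=\Bigl(\Pi_\tau+\sum_{\sigma\text{ even}}\Pi_\sigma\Bigr)\cap K_0^\perp.
\end{equation}

\begin{lemma}\label{lem:boxes}
We have $\dim E_\tau>n^2+r^2$.
\end{lemma}

\begin{proof}
The box $\Pi_\sigma$ contains the vectors $\xi_i\wedge\xi_j\otimes c_l$ with
$$a_{\sigma(1)-1}<i\le a_{\sigma(1)},\qquad a_{\sigma(2)+2}<j\le a_{\sigma(2)+3},\qquad a_{\sigma(3)-1}<l\le a_{\sigma(3)}.$$
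There are $0.99^3\cdot10^{18}N^3$ such triples $(i,j,l)$. All of them satisfy $i<j$, and different permutations give disjoint sets of triples. So the sum of four boxes has dimension greater than $3.8\cdot10^{18}N^3$. By \eqref{eq:K0} and \eqref{eq:sizes},
\[\dim E_\tau>0.6\cdot10^{18}N^3>10^{25}N^2>n^2+r^2.\qedhere\]
\end{proof}

Let $\mcE_1$ be the closure, in the disjoint union of the Grassmannians of $W^\vee_\C$, of the set of all spaces $E_\tau$, for all odd $\tau$ and all pairs of bases. On each locally closed subset of $\GL_n\times\GL_r$ on which $\dim E_\tau$ takes a given value, $E_\tau$ is given by a morphism defined over $\Q$. Hence $\mcE_1$ is defined over $\Q$ and has dimension at most $n^2+r^2$. By Lemma~\ref{lem:boxes}, it satisfies the hypothesis of Lemma~\ref{lem:generic}.

\subsection{A generic tensor}

\begin{proposition}\label{pro:kappa}
There exists $\kappa\in W$ with the following properties, in which all spaces are taken over $\C$.
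\begin{enumerate}
\item[(a)] The form $\kappa$ does not vanish on any $E\in\mcE_1$.
\item[(b)] For every nonzero $\xi\in X^\vee$, the restriction of $\kappa(\xi,\cdot,\cdot)$ to $X_0^\vee\times C$ has rank at least $2$.
\item[(c)] If $\alpha\in\End(X^\vee)$ and $\beta\in\End(C)$ satisfy $\kappa(\alpha\xi,\eta,c)=\kappa(\xi,\eta,\beta c)$ for all $\xi\in X^\vee$, $\eta\in X_0^\vee$, $c\in C$, then $\alpha$ and $\beta$ are multiplication by the same scalar.
\item[(d)] If $\alpha\in\GL(X_0^\vee)$ and $\beta\in\GL(C)$ satisfy $\kappa(\alpha\eta,\alpha\eta',c)=\kappa(\eta,\eta',\beta c)$ for all $\eta,\eta'\in X_0^\vee$, $c\in C$, then $\alpha$ and $\beta$ are scalars.
\end{enumerate}
\end{proposition}

\begin{proof}
As $W$ is Zariski dense in $W_\C$, it suffices to show that each property holds on a nonempty open subset of $W_\C$. We work over $\C$ and omit the subscript. For (a), apply Lemma~\ref{lem:generic}.

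(b) For fixed $\xi\neq0$, the restricted slice is a linear function of $\kappa$ with values in $X_0\otimes P$. Its image contains $\operatorname{pr}_{X_0}(\ker\xi)\otimes P$, and so has dimension at least $(n_0-1)r$. The tensors of rank at most one in $X_0\otimes P$ form a variety of dimension less than $n_0+r$. So (b) fails for the given $\xi$ on a set of codimension at least $(n_0-1)r-n_0-r>n$. Now let $\xi$ vary.

(c) This property says that a system of linear equations has a solution space of the least possible dimension. It is thus open, and one example suffices. Take a basis $u_i$ ($1\le i\le n_1$) of $X_1$ and a basis $e_i,e_i',f_j,f_j'$ ($1\le i\le n_1$, $0\le j\le r$) of $X_0$. Take $q_0,\dots,q_r\in P$, any $r$ of which are linearly independent, and put
$$\kappa=\sum_i e_i\wedge e_i'\otimes q_1+\sum_i u_i\wedge e_i\otimes q_2+\sum_j f_j\wedge f_j'\otimes q_j.$$
Taking for $\xi$ and $\eta$ the dual basis vectors of $f_j$ and $f_j'$, we find that $q_j\circ\beta\in\C q_j$ for all $j$. So $\beta$ is a scalar. Moreover, the map sending $\xi$ to its restricted slice takes the dual basis vectors of $u_i,e_i,e_i',f_j,f_j'$ to
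$$e_i\otimes q_2,\quad e_i'\otimes q_1,\quad -e_i\otimes q_1,\quad f_j'\otimes q_j,\quad -f_j\otimes q_j.$$
It is therefore injective, and so $\alpha$ is the same scalar.

(d) Restriction of $\kappa$ to $X_0^\vee\times X_0^\vee\times C$ gives a linear map $f\colon C\to\ext^2X_0$, and every such map arises in this way. With $g\in\GL(X_0)$ the transpose of $\alpha$, the equation in (d) reads
\begin{equation}\label{eq:stab}
\ext^2g\circ f=f\circ\beta.
\end{equation}
A generic $f$ is injective, and then $\beta$ is a scalar if $g$ is. It remains to exclude, for generic $f$, the elements $g$ for which $\rho=\min_{a\in\C}\rk(g-a)$ is positive. We claim that
\begin{equation}\label{eq:rank}
\rk(\ext^2g-b)\ge\rho n_0/10\quad\text{for all }b\in\C.
\end{equation}

Choose $v_1,\dots,v_k\in X_0$, with $k$ maximal, such that $v_1,gv_1,\dots,v_k,gv_k$ are linearly independent. Let $\pi$ be the projection modulo the span of these $2k$ vectors. By maximality, $\pi(v)\wedge\pi(gv)=0$ for all $v$. If $\rk\pi\ge2$, this forces $\pi g=a\pi$ for a scalar $a$, so $\rho\le2k$. Otherwise $\rho\le n_0-1\le2k$ as well. Now let $U=\langle v_1,\dots,v_k\rangle$. The image of $(\ext^2g-b)(U\wedge X_0)$ in $\ext^2(X_0/U)$ is $\overline{gU}\wedge(X_0/U)$, where $\overline{gU}$, the image of $gU$, has dimension $k$. As $2k\le n_0$, this space has dimension
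$$k(n_0-k)-\tfrac{k(k+1)}2\ \ge\ \tfrac{k(n_0-2)}4\ \ge\ \tfrac{\rho n_0}{10}.$$
This proves \eqref{eq:rank}.

Putting $\beta$ in triangular form, we see from \eqref{eq:rank} that, for fixed $(g,\beta)$, the solutions $f$ of \eqref{eq:stab} form a subspace of codimension at least $r\rho n_0/10$. The pairs $(g,\beta)$ with a given value of $\rho$ form a variety of dimension at most $2\rho n_0+1+r^2$. This is less than $r\rho n_0/10$, because $r>60$ and $n_0>20r$. So a generic $f$ satisfies \eqref{eq:stab} for no such pair.
\end{proof}

We fix such a $\kappa$. By (a) and Lemma~\ref{lem:generic} there is $M_1\in\N$ such that
\begin{equation}\label{eq:kappa}
M_1\in\kappa(E\cap W^\vee)\quad\text{for all $E\in\mcE_1$ defined over $\Q$.}
\end{equation}
By (d), there are $\eta_1,\eta_2\in X_0^\vee$ and $c_*\in C$ with $\kappa(\eta_1,\eta_2,c_*)\ne0$. We put
$$\omega=\eta_1\wedge\eta_2\otimes c_*\in W^\vee,\qquad\text{so that}\qquad\omega(K_0)=0,\quad\omega(\kappa)\neq0.$$

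Next define subspaces of $\ext^2X_\Q$ and $(X\otimes P)_\Q$ by
\begin{align*}
R_0&=\bigoplus_{\sigma\text{ even}}(U_\sigma\wedge U'_\sigma)_\Q,& R&=R_0+\{\kappa(\cdot,\cdot,c):c\in C_\Q\},\\
S_0&=\bigoplus_{\sigma\text{ even}}\bigl((U_\sigma\oplus U'_\sigma)\otimes P_\sigma\bigr)_\Q,& S&=S_0+\{\kappa(\xi,\cdot,\cdot):\xi\in X^\vee_\Q\},
\end{align*}
and let
$$K=\{w\in W_\Q: w(\cdot,\cdot,c)\in R\text{ and }w(\xi,\cdot,\cdot)\in S\text{ for all }c\in C,\ \xi\in X^\vee\}.$$

\begin{lemma}\label{lem:K}
We have $K=(K_0)_\Q\oplus\Q\kappa$.
\end{lemma}

\begin{proof}
Clearly $K$ contains $K_0$ and $\kappa$, and the sum is direct since $\omega(\kappa)\ne0$. Let $w\in K$. There are rational endomorphisms $\alpha$ of $X^\vee_\Q$ and $\beta$ of $C_\Q$ such that
$$w(\xi,\cdot,\cdot)-\kappa(\alpha\xi,\cdot,\cdot)\in S_0,\qquad w(\cdot,\cdot,c)-\kappa(\cdot,\cdot,\beta c)\in R_0$$
for all $\xi$ and $c$. For $\eta\in X_0^\vee$ it follows that $\kappa(\alpha\xi,\eta,c)=w(\xi,\eta,c)=\kappa(\xi,\eta,\beta c)$. By (c), after subtracting a multiple of $\kappa$ we may assume that the slices of $w$ lie in $R_0$ and $S_0$, respectively. The first condition places $w$ in $\bigoplus_{\sigma,\sigma'}((U_\sigma\wedge U'_\sigma)\otimes P_{\sigma'})_\Q$. The second forces the components with $\sigma\ne\sigma'$ to vanish.
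\end{proof}

\subsection{The groups $G_t$}\label{subsec:groups}
Define lattices
$$T=\ext^2X/(R\cap\ext^2X),\qquad Y=\Hom(X,C)\cap S^\perp,$$
where $y\in\Hom(X,C)$ is evaluated on $x\otimes\lambda\in X\otimes P$ as $\lambda(y(x))$. A bar denotes the projection $\ext^2X\to T$. For $\theta\in\Hom(T,C)$ and $\mu\in\Hom(X,Y)$ define $\tilde\theta,\partial\mu\in W^\vee$ by
$$\tilde\theta(x\wedge x')=\theta(\overline{x\wedge x'}),\qquad\partial\mu(x\wedge x')=\mu(x')(x)-\mu(x)(x').$$
Let $\mcB\le W^\vee$ be the subgroup generated by all $\tilde\theta$ and $\partial\mu$. An element $w\in W_\Q$ is killed by all $\tilde\theta$ if and only if its slices $w(\cdot,\cdot,c)$ lie in $R$. It is killed by all $\partial\mu$ if and only if its slices $w(\xi,\cdot,\cdot)$ lie in $S$, as one sees by taking $\mu=\xi\otimes y$. Hence $\mcB^\perp=K$, and there is $M_2\in\N$ with
\begin{equation}\label{eq:cobound}
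M_2\,(K^\perp\cap W^\vee)\subseteq\mcB\subseteq K^\perp.
\end{equation}

For $x\in X$ write $Y(x)=\{y(x):y\in Y\}\le C$.

\begin{lemma}\label{lem:Y}
There is $M_3\in\N$ such that $M_3\,\eta(x)\,C\subseteq Y(x)$ for all $x\in X$ and $\eta\in X_0^\vee$.
\end{lemma}

\begin{proof}
Let $Y_0$ consist of the elements of $Y$ which vanish on $X_1$. Its annihilator in $(X_0\otimes P)_\C$ is the projection of $S_\C$, which by (b) contains no tensor of rank one. Apply Lemma~\ref{lem:null} to the cone of tensors of rank at most one and the natural map $X_0\otimes P\to Y_0^\vee$. We obtain $M_3\in\N$ such that $M_3\in\lambda(Y_0(u))$ for all primitive $u\in X_0$ and $\lambda\in P$. By the elementary divisor theorem, $M_3C\subseteq Y_0(u)$. If the $X_0$-component of $x$ is $mu$, with $u$ primitive, then $m$ divides $\eta(x)$ and $Y(x)\supseteq mY_0(u)$.
\end{proof}

Put $M=M_0M_1M_2M_3$ and
$$\psi_t=\phi+tM\omega\qquad(t\in\Z).$$
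Choose a basis $(e_i)$ of $X$ which is the union of bases of $X_0$ and $X_1$, with dual basis $(e_i^*)$, and let
$$\sfb(x,x')=\sum_{i<j}e_i^*(x)\,e_j^*(x')\,e_i\wedge e_j .$$
This map is bilinear, and $\sfb(x,x')-\sfb(x',x)=x\wedge x'$. For $\psi\in W^\vee$ let $G(\psi)$ be the set $X\times Y\times T\times C$ with the multiplication
\begin{multline}\label{eq:mult}
(x,y,z,c)(x',y',z',c')=\\
\bigl(x+x',\ y+y',\ z+z'+\overline{\sfb(x,x')},\ c+c'+y'(x)+\psi(\sfb(x,x'))\bigr).
\end{multline}
This is a central extension of $V=X\oplus Y$ by $D=T\oplus C$, and hence a $\T$-group. Its commutator map $V\times V\to D$ is
\begin{equation}\label{eq:comm}
[x+y,x'+y']_\psi=\overline{x\wedge x'}+y'(x)-y(x')+\psi(x\wedge x').
\end{equation}
We define
$$G_t=G(\psi_t).$$
These groups have class $2$. Their Hirsch length is independent of $t$ and at most $n+nr+\binom n2+r<n^2<10^{25}N^2$.

\subsection{Counting subgroups}\label{subsec:count}
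Let $\Delta$ be a $\T$-group with $h(\Delta/Z(\Delta))\le N$. Every subgroup of $\Delta/Z(\Delta)$ can then be generated by $N$ elements.

The subset $A=Y\oplus C$ is an abelian normal subgroup of $G(\psi)$. The quotient $Q=G(\psi)/A$, with underlying set $X\times T$, does not depend on $\psi$. Neither does the action of $Q$ on $A$, which is given by $(x,z)\cdot(y+c)=y+c+y(x)$. Thus $G(\psi)\times\Delta$ is an extension of $Q\times\Delta$ by the module $A$. By \eqref{eq:mult}, its cocycle is the pullback of $\psi\circ\sfb$ along the projection $Q\times\Delta\to X$.

A subgroup $H$ of finite index in $G(\psi)\times\Delta$ determines a pair $(H_1,B)$. Here $H_1=HA/A$ has finite index in $Q\times\Delta$, and $B=H\cap A$ is an $H_1$-submodule of finite index in $A$. For any such pair let
$$\Psi(H_1,B)=\{\psi\in W^\vee:\ \psi\circ\sfb\text{ has trivial class in }H^2(H_1,A/B)\}.$$
This is a subgroup of $W^\vee$. The subgroups $H$ with a given pair correspond to the complements of $A/B$ in the extension of $H_1$ by $A/B$ defined by $\psi\circ\sfb$. They exist if and only if $\psi\in\Psi(H_1,B)$, and in that case there are $|Z^1(H_1,A/B)|$ of them. Therefore
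\begin{equation}\label{eq:zeta}
\zeta_{G(\psi)\times\Delta}(s)=\sum_{(H_1,B)\,:\ \psi\in\Psi(H_1,B)}|Z^1(H_1,A/B)|\,\bigl(|Q\times\Delta:H_1|\,|A:B|\bigr)^{-s}.
\end{equation}

Fix a pair $(H_1,B)$. Write $\Psi=\Psi(H_1,B)$ and $B_0=B\cap C$. Let $\Lambda$ and $\Lambda'$ be the images in $X$ of $H_1$ and $H_1\cap(Q\times Z(\Delta))$, respectively. Then $\Lambda/\Lambda'$ is a section of $\Delta/Z(\Delta)$, and so can be generated by $N$ elements.

\begin{lemma}\label{lem:Psi}\
\begin{enumerate}
\item We have $\mcB\subseteq\Psi$.
\item If $\psi\in W^\vee$ satisfies $\psi(\ext^2\Lambda)\subseteq B_0$, then $\psi\in\Psi$.
\item Let $\psi\in\Psi$ and let $\sigma$ be even. If $u\in\Lambda'\cap U_\sigma$, $u'\in\Lambda'\cap U'_\sigma$, and $\lambda\in(P_\sigma)_\Q$ satisfies $\lambda(B_0)\subseteq\Z$, then $\lambda(\psi(u\wedge u'))\in\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
A symmetric bilinear map from a lattice to an abelian group is a coboundary, since the extension it defines is abelian and hence split. In the situation of (2), $\psi\circ\sfb$ is symmetric on $\Lambda$ modulo $B_0$. This proves (2).

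For (1), the cocycle $\tilde\theta\circ\sfb$ is the coboundary of the cochain $(x,z)\mapsto-\theta(z)$ on $Q$. The coboundary of the cochain $(x,z)\mapsto\mu(x)\in A$ is the bilinear map $(x,x')\mapsto\mu(x')(x)$. It differs from $\partial\mu\circ\sfb$ by a symmetric bilinear map $X\times X\to C$.

For (3), let $H\le G(\psi)\times\Delta$ be a subgroup with pair $(H_1,B)$. It contains elements of $G(\psi)\times Z(\Delta)$ with $V$-components $u+y$ and $u'+y'$, for some $y,y'\in Y$. As $u\wedge u'\in R$, their commutator is
$$y'(u)-y(u')+\psi(u\wedge u')\in H\cap C=B_0.$$
Now apply $\lambda$. It kills the first two terms, because $u\otimes\lambda$ and $u'\otimes\lambda$ lie in $S$.
\end{proof}

The next proposition is the key step.

\begin{proposition}\label{pro:key}
If $\Psi$ meets $\phi+\Z\omega$, then $M_0M_1M_2\,\omega\in\Psi$.
\end{proposition}

\begin{proof}
Let $\psi\in\Psi\cap(\phi+\Z\omega)$, and note that $\psi$ agrees with $\phi$ on $K_0$. It suffices to prove, for each prime $p$, that $M_0M_1M_2\,\omega$ lies in $\Psi_{(p)}=\Psi\otimes\Z_{(p)}$.

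Choose bases $x_1,\dots,x_n$ of $X$ and $c_1,\dots,c_r$ of $C$ such that
$$\Lambda=\bigoplus_i\Z d_ix_i,\quad d_n\mid\dots\mid d_1,\qquad B_0=\bigoplus_l\Z m_lc_l,\quad m_1\mid\dots\mid m_r,$$
with $d_i,m_l\in\N$. Let $(\xi_i)$ and $(\lambda_l)$ be the dual bases. The function
$$\ell(i,j,l)=v_p(d_i)+v_p(d_j)-v_p(m_l)$$
is non-increasing in each argument. For $\sigma\in S_3$ put $\ell_\sigma=\ell(i_\sigma,j_\sigma,l_\sigma)$.

\emph{Step 1: for even $\sigma$ we have $\ell_\sigma\ge-v_p(M_0)$.}
The sublattice $F=U_\sigma\cap\langle x_i:i\ge i_\sigma\rangle$ is saturated in $X$, has rank at least $2N$, and satisfies $d_{i_\sigma}F\subseteq\Lambda$. The image of the map $F\to\Lambda/\Lambda'$, $u\mapsto d_{i_\sigma}u+\Lambda'$, can be generated by $N$ elements. By the elementary divisor theorem, its kernel contains a direct summand $\overline U$ of $F$ of rank $N$. Thus $\overline U\le U_\sigma$ is saturated and $d_{i_\sigma}\overline U\subseteq\Lambda'$. In the same way we find a saturated sublattice $\overline{U}{}'\le U'_\sigma$ of rank $N$ with $d_{j_\sigma}\overline{U}{}'\subseteq\Lambda'$. Finally, $P_\sigma\cap\langle\lambda_l:l\ge l_\sigma\rangle$ has a direct summand $\overline P$ of rank $N$, and every $\lambda\in\overline P$ maps $B_0$ into $m_{l_\sigma}\Z$. By Lemma~\ref{lem:Psi}(3),
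$$\frac{d_{i_\sigma}d_{j_\sigma}}{m_{l_\sigma}}\;\phi\bigl((\overline U\wedge\overline{U}{}')\otimes\overline P\bigr)\subseteq\Z.$$
The lattice $(\overline U\wedge\overline{U}{}')\otimes\overline P$ is saturated in $W$ and spans a member of $\mcE_0$. By \eqref{eq:phi}, $\phi$ takes the value $M_0$ on it. The claim follows.

\emph{Step 2: for some odd $\tau$ we have $\ell_\tau\ge-v_p(M_0)$.}
As $\sigma$ runs over the even permutations, each of $\sigma(1)$, $\sigma(2)$, $\sigma(3)$ takes each of the values $1,2,3$ once. The same holds for the odd permutations. Hence
\begin{equation}\label{eq:trade}
\sum_{\sigma\text{ even}}\ell_\sigma=\sum_{\tau\text{ odd}}\ell_\tau,
\end{equation}
and the claim follows from Step 1.

\emph{Step 3: conclusion.}
Form the space $E_\tau$ of \eqref{eq:Etau} with this $\tau$ and the bases $(\xi_i)$, $(c_l)$. It belongs to $\mcE_1$ and is defined over $\Q$. By \eqref{eq:kappa} there is $\epsilon\in E_\tau\cap W^\vee$ with $\epsilon(\kappa)=M_1$. The element $\epsilon$ is an integral combination of basis vectors $\xi_i\wedge\xi_j\otimes c_l$ of $W^\vee$ from the four boxes. By Steps 1 and 2 and monotonicity, each of these has $\ell(i,j,l)\ge-v_p(M_0)$. Such a vector maps $\ext^2\Lambda$ onto $\Z d_id_jc_l$, so Lemma~\ref{lem:Psi}(2) gives
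$$M_0\,\epsilon\in\Psi_{(p)}.$$
On the other hand, $M_1\omega-\omega(\kappa)\epsilon$ vanishes on $K_0$ and on $\kappa$. By Lemma~\ref{lem:K} it vanishes on $K$. So \eqref{eq:cobound} and Lemma~\ref{lem:Psi}(1) give
$$M_2\bigl(M_1\omega-\omega(\kappa)\epsilon\bigr)\in\Psi.$$
Multiplying by $M_0$, we obtain $M_0M_1M_2\,\omega\in\Psi_{(p)}$.
\end{proof}

\subsection{Isomorphisms}
We write $[\,,]_t$ for the map \eqref{eq:comm} with $\psi=\psi_t$. The complex Lie algebra of $G_t$ is $V_\C\oplus D_\C$ with this bracket. By Lemma~\ref{lem:Y} we have $[X,Y]_t\otimes\C=C_\C$, and so the derived algebra is $D_\C$. In the rest of this subsection all spaces are taken over $\C$.

For $y\in Y$ we have $\dim[y,V]_t\le r$. For $v=x+y$ with $x\ne0$, the image of $[v,V]_t$ in $D/C=T$ is $\overline{x\wedge X}$. Now $R$ lies in the sum of $\ext^2X_1$ and a space of dimension at most $r$, and $\dim((x\wedge X)\cap\ext^2X_1)\le n_1$. Hence
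$$\dim[v,V]_t\ge(n-1)-n_1-r>r.$$
It follows that
\begin{equation}\label{eq:breadth}
Y=\{v\in V:\dim[v,V]_t\le r\},\qquad C=[Y,V]_t.
\end{equation}
As nonzero elements of $Y$ do not commute with $X$, it also follows that $D$ is the centre.

\begin{proposition}\label{pro:iso}
Let $t,t'\in\Z$. A pair $(g_V,g_D)\in\GL(V)\times\GL(D)$ satisfies
\begin{equation}\label{eq:iso}
g_D[v,v']_t=[g_Vv,g_Vv']_{t'}\quad\text{for all }v,v'\in V
\end{equation}
if and only if $t=t'$ and
$$g_V(x+y)=a\,(x+\mu(x)+y),\qquad g_D(z+c)=a^2\,(z+\theta(z)+c)$$
for some $a\in\C^*$, $\mu\in\Hom(X,Y)$, and $\theta\in\Hom(T,C)$ with $\partial\mu=\tilde\theta$.
\end{proposition}

\begin{proof}
Sufficiency is immediate from \eqref{eq:comm}. Assume that \eqref{eq:iso} holds. By \eqref{eq:breadth}, $g_VY=Y$ and $g_DC=C$. Let $g\in\GL(X)$ be the map induced on $V/Y$, and let $k\in\GL(C)$ be the restriction of $g_D$. Reading \eqref{eq:iso} modulo $C$ shows that $\ext^2g$ preserves $R$. Reading it on $X\times Y$ shows that $g_Vy=k\circ y\circ g^{-1}$ for $y\in Y$. Hence the map $x\otimes\lambda\mapsto gx\otimes(\lambda\circ k^{-1})$ preserves $S=Y^\perp$. Consequently $K$ is preserved by the map $\gamma\in\GL(W)$ given by
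$$(\gamma w)(\xi,\xi',c)=w(\xi\circ g,\ \xi'\circ g,\ k^{-1}c).$$

By property (b), every tensor of rank one in $S$ lies in $S_0$. So $X_1$ is the span of the first factors of these tensors, and $gX_1=X_1$. By Lemma~\ref{lem:K}, $K_0=K\cap(\ext^2X_1\otimes P)$ is preserved by $\gamma$, and $\gamma\kappa\in b\kappa+K_0$ for some $b\in\C^*$. Thus
\begin{equation}\label{eq:gk}
\kappa(\xi\circ g,\ \eta\circ g,\ k^{-1}c)=b\,\kappa(\xi,\eta,c)\quad\text{for }\xi\in X^\vee,\ \eta\in X_0^\vee,\ c\in C.
\end{equation}
Taking $\xi\in X_0^\vee$ and applying (d), we find that $k$ is a scalar and that $g$ acts on $X_0^\vee$ as a scalar $a$. Moreover $a^2=bk$. Now \eqref{eq:gk} says that $\kappa(\xi\circ g-a\xi,\eta,c)=0$ for all $\xi,\eta,c$ as above. By property (b), $g=a$.

We may therefore write $g_Vx=a(x+\mu(x))$ and $g_Dz=a^2(z+\theta(z))$ for $x\in X$, $z\in T$, while $g_Vy=ka^{-1}y$ and $g_Dc=kc$ for $y\in Y$, $c\in C$. On $X\times X$, equation \eqref{eq:iso} becomes
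$$k\psi_t-a^2\psi_{t'}=a^2(\partial\mu-\tilde\theta).$$
The right-hand side vanishes on $K$. Restricting to $K_0$, on which $\omega$ vanishes and $\phi$ does not, gives $k=a^2$. Evaluating at $\kappa$ then gives $(t-t')M\omega(\kappa)=0$. So $t=t'$ and $\partial\mu=\tilde\theta$.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}
The class and the Hirsch length of $G_t$ were dealt with in Section~\ref{subsec:groups}. An isomorphism between the complex Lie algebras of $G_t$ and $G_{t'}$ induces, on the abelianizations and the derived algebras, a pair satisfying \eqref{eq:iso}. So (1) follows from Proposition~\ref{pro:iso}.

By Proposition~\ref{pro:key}, if a subgroup $\Psi(H_1,B)$ contains one of the maps $\psi_t$, then it contains $M\omega$ and hence all of them. So the sum \eqref{eq:zeta} for $\psi=\psi_t$ is independent of $t$, term by term. This proves (2).\qed

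\section{Corollaries and porisms}\label{sec:cor}

We keep the notation of Section~\ref{sec:proof}. Corollaries~\ref{cor:cc} to \ref{cor:irr} together prove Theorem~\ref{thm:variants}.

\subsection{Commensurability, class, and Hirsch length}

\begin{corollary}
If $t\ne t'$, then $G_t$ and $G_{t'}$ are neither commensurable nor quasi-isometric, and there is no prime $p$ for which their pro-$p$ completions are commensurable.
\end{corollary}

\begin{proof}
Commensurability of the groups, or of their pro-$p$ completions, would make their Lie algebras isomorphic over $\Q$, or over $\Q_p$. Quasi-isometric $\T$-groups have isomorphic associated graded real Lie algebras, by \cite{Pansu}, and a Lie algebra of class $2$ is isomorphic to its associated graded algebra. As each of these fields embeds in $\C$, all three cases contradict Theorem~\ref{thm:main}(1).
\end{proof}

\begin{corollary}\label{cor:class}
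For every $k\ge2$ there is $h_k$ such that, for every $h\ge h_k$, there are infinitely many isospectral $\T$-groups of class $k$ and Hirsch length $h$ with pairwise non-isomorphic complex Lie algebras. One may take $h_2=10^{51}$.
\end{corollary}

\begin{proof}
Let $\Delta_0$ be a $\T$-group of class $k$, or the trivial group if $k=2$. Apply Theorem~\ref{thm:main} with $N=\max\{10^{13},h(\Delta_0)\}$ and $\Delta=\Delta_0\times\Z^m$, for any $m\ge0$. By the Krull--Schmidt theorem for finite-dimensional Lie algebras, the complex Lie algebras of the groups $G_t\times\Delta$ remain pairwise non-isomorphic.
\end{proof}

\subsection{Conjugacy classes of subgroups}

\begin{corollary}\label{cor:cc}
The zeta function $\zeta^{\mathrm{cc}}_{G_t}(s)$ is independent of $t$.
\end{corollary}

\begin{proof}
Let $G$ be a finitely generated group with $a_m(G)$ subgroups of index $m$, falling into $a^{\mathrm{cc}}_m(G)$ conjugacy classes. By the orbit-counting lemma, the number of isomorphism classes of $G$-sets of size $m$ is $|\Hom(G\times\Z,S_m)|/m!$. Decomposing $G$-sets into orbits and applying the exponential formula gives the well-known identity
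$$\prod_{m\ge1}(1-q^m)^{-a^{\mathrm{cc}}_m(G)}=\sum_{m\ge0}\frac{|\Hom(G\times\Z,S_m)|}{m!}\,q^m=\exp\sum_{m\ge1}\frac{a_m(G\times\Z)}{m}\,q^m;$$
cf.\ \cite[Exercise~5.13]{Stanley}. Now apply Theorem~\ref{thm:main}(2) with $\Delta=\Z$.
\end{proof}

\subsection{Normal subgroups}
The groups $G_t$ all have the same underlying set. Since $\omega$ only involves $X_0$-components, Lemma~\ref{lem:Y} gives
\begin{equation}\label{eq:absorb}
M\omega(\sfb(x,x')),\ M\omega(x\wedge x')\ \in\ Y(x)\cap Y(x')\qquad\text{for all }x,x'\in X.
\end{equation}

\begin{corollary}\label{cor:normal}
The groups $G_t$ have the same normal subgroups, with the same cosets. In particular, $\zeta^{\nl}_{G_t}(s)$ is independent of $t$.
\end{corollary}

\begin{proof}
Let $H\nl G_t$ and $t'\in\Z$. If an element of $H$ has $X$-component $x$, then taking commutators with $Y$ shows that $Y(x)\subseteq H$. By \eqref{eq:mult} and \eqref{eq:absorb}, the products in $G_t$ and in $G_{t'}$ of two elements, one of which lies in $H$, differ by an element of $H\cap C$. This difference depends only on the $X$-components of the factors. Hence, for every $g$, the sets $gH$ and $Hg$ are the same for both multiplications. In $G_{t'}$ we thus have $gH=H$ for $g\in H$ and $gH=Hg$ for all $g$. So $H\nl G_{t'}$.
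\end{proof}

\subsection{Isomorphic and pro-isomorphic subgroups}

\begin{corollary}\label{cor:iso}
The zeta functions $\zeta^{\mathrm{iso}}_{G_t}(s)$ and $\zeta^{\wedge}_{G_t}(s)$ are independent of $t$.
\end{corollary}

\begin{proof}
A subgroup $H$ of finite index in $G_t$ determines sublattices $\Lambda_V=HD/D$ of $V$ and $\Lambda_D=H\cap D$ of $D$, both of finite index. A pair of such sublattices arises if and only if $[\Lambda_V,\Lambda_V]_t\subseteq\Lambda_D$. It then arises from exactly $|D:\Lambda_D|^{\rk V}$ subgroups, each of index $|V:\Lambda_V|\,|D:\Lambda_D|$.

The centre of $H$ is $\Lambda_D$, and a central extension of a lattice is determined by its commutator map. So $H\cong G_t$ if and only if $(\Lambda_V,\Lambda_D)=(g_VV,g_DD)$ for a pair $(g_V,g_D)$ over $\Q$ which satisfies \eqref{eq:iso} with $t'=t$. Likewise, $H$ and $G_t$ have isomorphic profinite completions if and only if, for each prime $p$, the analogous condition holds over $\Q_p$ for the $p$-adic completions of the lattices. Either condition implies that $[\Lambda_V,\Lambda_V]_t\subseteq\Lambda_D$. By Proposition~\ref{pro:iso}, applied after embedding $\Q_p$ in $\C$, neither condition depends on $t$.
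\end{proof}

\subsection{Representation zeta functions}

\begin{corollary}\label{cor:irr}
The zeta function $\zeta^{\mathrm{irr}}_{G_t}(s)$ is independent of $t$.
\end{corollary}

\begin{proof}
We use the standard description of the finite-dimensional irreducible representations of a $\T$-group $G$ of class $2$; cf.\ \cite[Section~2.4]{SV}. Their twist classes correspond bijectively to the characters $\chi$ of finite order of $[G,G]$. The class corresponding to $\chi$ has dimension $|G:\Rad\chi|^{1/2}$, where $\Rad\chi=\{g\in G:\chi([g,G])=1\}$.

By \eqref{eq:comm} and \eqref{eq:absorb}, the subgroup $[G_t,G_t]$ of $D$ does not depend on $t$. An element of $G_t$ with $V$-component $x+y$ lies in $\Rad\chi$ if and only if
$$\chi(Y(x))=1\quad\text{and}\quad\chi\bigl(\overline{x\wedge x'}-y(x')+\psi_t(x\wedge x')\bigr)=1\ \text{ for all }x'\in X.$$
By \eqref{eq:absorb}, once the first condition holds, the second does not depend on $t$.
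\end{proof}

\begin{remark}
The constants in Section~\ref{subsec:families} were chosen to keep the estimates simple, and the bound $10^{51}$ is far from optimal. It would be interesting to know the least Hirsch length in which an infinite isospectral family of $\T$-groups exists. Our construction also leaves open whether isospectral $\T$-groups can have different nilpotency classes.
\end{remark}

\end{document}
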